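\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\bP{\mathbb{P}}
\def\E{\mathbb{E}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\s{\mathsf{s}}
\def\vep{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rad}{rad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\title{Precise upper deviation estimates for the maximum of two-dimensional Ginzburg--Landau fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We compute the exact asymptotics of the upper tail of the maximum of a two-dimensional gradient field with uniformly convex potential, in a box of size $N$. The field is in general not Gaussian, and it has no tree structure. A single formula covers every deviation that is $O(\log N)$ and large compared with $\log\log N$. Conditionally on such a deviation, the location of the maximum, the overshoot and the extremal process converge jointly. The limiting decorations form a family that is continuous up to and including the critical parameter.
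\end{abstract}

\section{Introduction}
Let $Q_N:=(-N,N)^2\cap\Z^2$. The Ginzburg--Landau field on $Q_N$ is the random function $\phi:\Z^2\to\R$ that vanishes outside $Q_N$ and has law
\[\bP_N(d\phi)\propto\exp\Big(-\sum_eV(\nabla\phi(e))\Big)\prod_{x\in Q_N}d\phi(x),\]
the sum being over the edges that touch $Q_N$. Throughout the article we assume that
\begin{equation}\label{asV}
V\in C^2(\R)\text{ is even},\qquad 0<c_-\le V''\le c_+,\qquad V''\text{ is Lipschitz}.
\end{equation}
The choice $V(t)=t^2/2$ gives the discrete Gaussian free field (DGFF). We write $M_N:=\max_{Q_N}\phi$, and $x_N^*$ for the almost surely unique point where it is attained.

The extremes of such logarithmically correlated fields are expected to behave like those of a branching random walk. For the DGFF, Bramson, Ding and Zeitouni \cite{BDZ} proved that the centered maximum converges in law, and Biskup and Louidor \cite{BL} described the extremal process and its clusters. Ding and Zeitouni \cite{DZ} found the right tail up to constant factors, for deviations smaller than $\sqrt{\log N}$. Under (\ref{asV}), the field rescales to a Gaussian free field \cite{NS,GOS,Miller}, and $\mathrm{Var}\,\phi(0)\sim g\log N$ for some $g=g(V)>0$. Belius and Wu \cite{BW} showed that $M_N/\log N\to2\sqrt g$. Wu and Zeitouni \cite{WZ} obtained tightness along a subsequence, and Schweiger, Wu and Zeitouni \cite{SWZ} proved that $M_N-\sqrt g(2\log N-\frac34\log\log N)$ is tight.

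Upper deviations are understood much more precisely on trees. For the branching random walk, Luo \cite{Luo} proved that the probability of a deviation of linear size is equivalent to a constant $C(\theta)$ times the mean number of particles above the level. He also showed that the conditioned extremal process converges to a decoration $D(\theta)$. Chataignier and Luo \cite{CL} treated moderate deviations up to the diffusive scale. For branching Brownian motion, see \cite{CR,BH,BBCM}. These works rely on the independence of the subtrees along a spine.

Our aim is to establish this picture for Ginzburg--Landau fields, where neither independence nor Gaussian calculus is available, and to treat moderate and large deviations together. To our knowledge, the two theorems below are new even for the DGFF.

For $x\in Q_N$ and $\theta\ge0$, let $d_x:=N-|x|_\infty$ and
\[\bP^\theta_{N,x}(d\phi):=\frac{e^{\theta\phi(x)}}{\E_N(e^{\theta\phi(x)})}\bP_N(d\phi),\qquad\eta:=\phi(x+\cdot)-\phi(x).\]
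We denote by $\rad(z)$ the conformal radius of $\mathsf Q:=(-1,1)^2$ seen from $z$. The space $\R^{\Z^2}$ carries the product topology. The first statement introduces the constants of the problem.

\begin{proposition}\label{onepoint}
(i) For each $\theta\ge0$ there is a law $\mathbf P^\theta$ on $\R^{\Z^2}$, weakly continuous in $\theta$, such that the law of $\eta$ under $\bP^{\theta_N}_{N,x_N}$ converges to $\mathbf P^\theta$ whenever $\theta_N\to\theta$ and $d_{x_N}\to\infty$.

(ii) There exist $g>0$ and a continuous function $\Psi:[0,\infty)\to(0,\infty)$ such that, uniformly for $(\theta,x/N)$ in compact subsets of $[0,\infty)\times\mathsf Q$,
\[\E_N(e^{\theta\phi(x)})\sim\Psi(\theta)\big(N\rad(x/N)\big)^{g\theta^2/2}.\]
\end{proposition}

Set $\theta^*:=2/\sqrt g$ and, for $\theta>\theta^*$,
\[C(\theta):=\mathbf P^\theta(\eta(y)\le0\text{ for all }y\in\Z^2).\]
We consider levels $u_N$ such that
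\begin{equation}\label{asu}
u_N=O(\log N)\quad\text{and}\quad\frac{u_N-2\sqrt g\log N}{\log\log N}\to\infty,\qquad\text{and we put }\theta_N:=\frac{u_N}{g\log N}.
\end{equation}

\begin{theorem}\label{tail}
Assume (\ref{asV}) and (\ref{asu}). As $N\to\infty$,
\begin{align*}
\bP_N(M_N\ge u_N)&\sim C(\theta_N)\,\E_N\big(\#\{x:\phi(x)\ge u_N\}\big)\\
&\sim\frac{C(\theta_N)\Psi(\theta_N)}{\theta_N\sqrt{2\pi g\log N}}\,N^{2-g\theta_N^2/2}\int_{\mathsf Q}\rad(z)^{g\theta_N^2/2}dz.
\end{align*}
Moreover $C(\theta)\in(0,1)$ for $\theta>\theta^*$, and $C(\theta)/(\theta-\theta^*)$ extends to a continuous, strictly positive function on $[\theta^*,\infty)$.
\end{theorem}

\begin{remark}
In particular, there is $C^*\in(0,\infty)$ such that for $\log\log N\ll z\ll\log N$,
\[\bP_N(M_N\ge2\sqrt g\log N+z)\sim\frac{C^*z}{(\log N)^{3/2}}\exp\Big(-\theta^*z-\frac{z^2}{2g\log N}\Big).\]
Thus the tail has a universal form in this whole range, whatever $V$. For a branching random walk, the analogous formula depends on the step law beyond the diffusive scale, see \cite{CL}. We do not treat the window $u_N=2\sqrt g\log N+O(\log\log N)$, which contains the typical values of $M_N$.
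\end{remark}

Let $\eta_N^*:=\phi(x_N^*+\cdot)-M_N$ be the field seen from its tip, and let $\mathcal E_N:=\sum_{x\in Q_N}\delta_{\phi(x)-M_N}$ be the extremal process. Point measures are given the vague topology.

\begin{theorem}\label{cond}
Assume (\ref{asV}). There are random fields $D(\theta)$, $\theta\ge\theta^*$, with the following property. If (\ref{asu}) holds and $\theta_N\to\theta$, then conditionally on $\{M_N\ge u_N\}$,
\[\big(x_N^*/N,\ M_N-u_N,\ \eta_N^*,\ \mathcal E_N\big)\to\Big(\mathbf z,\ \mathbf e,\ D(\theta),\ \sum_{y\in\Z^2}\delta_{D(\theta)(y)}\Big)\quad\text{in law}.\]
Here $\mathbf z$, $\mathbf e$ and $D(\theta)$ are independent, $\mathbf z$ has density proportional to $\rad^{g\theta^2/2}$ on $\mathsf Q$, and $\mathbf e$ is exponential with parameter $\theta$. For $\theta>\theta^*$, the law of $D(\theta)$ is $\mathbf P^\theta(\,\cdot\mid\eta\le0)$.
\end{theorem}

\begin{remark}
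We also show that $D(\theta)\to D(\theta^*)$ in law as $\theta\downarrow\theta^*$. For the DGFF, $g=1/(2\pi)$ and $\mathbf P^\theta$ is the law of the free field pinned at the origin, minus $\theta$ times the potential kernel.
\end{remark}

As in \cite{BBCM,Luo}, we tilt the measure at the tip and explore backwards from it. The spine is replaced by concentric averages, as in \cite{BL,BW,SWZ}. Two ingredients make this possible here.

The first is Proposition \ref{flux}. It allows us to replace $V'(\nabla\phi)$ by a multiple of $\nabla\phi$, with a polynomially small error, against any observable that is Lipschitz for the supremum norm. With Stein's method, it couples the backward spine to a Brownian motion independent of the field near the tip. Its proof combines the coupling of Funaki and Spohn \cite{FS}, the use of sloped dynamics as correctors from Armstrong and Dario \cite{AD}, and the oscillating test functions of Murat and Tartar \cite{MT}. Quantitative central limit theorems for this model were obtained by other means in \cite{Wu}, building on \cite{AW}. We use neither these nor the harmonic coupling of \cite{Miller}.

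The second is log-concavity, which replaces the local limit theorem. It applies because the event that a given site carries the maximum is convex.

Section \ref{pre} contains the change of measure, Proposition \ref{flux} and the proof of Proposition \ref{onepoint}. In Section \ref{aux} we estimate the probability that the tilted site is the maximum. The two theorems are deduced in Section \ref{proofs}, and Section \ref{extra} gives further properties of $D(\theta)$.

We write $n:=\log N$. The parameter $\theta$ stays in a bounded interval $[0,\Theta]$ with $\Theta>\theta^*$. Positive constants $c,C$ may vary between occurrences. They depend on $V$ and $\Theta$, and in Sections \ref{aux}--\ref{extra} also on the supremum of the wall $\beta$ defined below.

\section{Decomposition of the field from its tip}\label{pre}
\subsection{Notation and classical estimates}
Edges are oriented as $e=(y,y+e_i)$, $i=1,2$. A function $v$ on vertices is evaluated on $e$ at $y$. We set $v^+(e):=v(y+e_i)$ and $\nabla v:=v^+-v$. We denote by $\nabla^*$ the adjoint of $\nabla$ for the $\ell^2$ product $\la\cdot,\cdot\ra$, and $\Delta:=-\nabla^*\nabla$. Let $Q_R(z):=z+Q_R$ and $\osc:=\max-\min$.

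We use the following facts on the simple random walk, see \cite{LL}. The potential kernel $\mathfrak a$ satisfies $\mathfrak a(0)=0$, $\Delta\mathfrak a=\delta_0$ and $2\pi\mathfrak a(y)=\log|y|+\kappa+O(|y|^{-2})$ for a constant $\kappa$. The Dirichlet Green function $G=(-\Delta)^{-1}$ of $Q_N$ satisfies, for $x,z\in Q_N$ and $L\ge1$,
\begin{equation}\label{green}
G(x,z)=\frac1{2\pi}\log_+\frac{d_x}{1+|x-z|}+O(1),\qquad\sum_{z:\,d_z\le L}G(x,z)\le CL^2.
\end{equation}
If $x/N$ stays in a compact subset of $\mathsf Q$, then $2\pi G(x,x)=\log(N\rad(x/N))+\kappa+o(1)$ and $G(x,x)-G(x,x+y)\to\mathfrak a(y)$.

Given a box $Q$, boundary values $b$ and a charge $\rho:Q\to\R$, let $\bP_Q^{b,\rho}$ be the law with density proportional to $\exp(-\sum_eV(\nabla\phi(e))+\la\rho,\phi\ra)$ and with $\phi=b$ on the outer boundary. Conditionally on the field outside a smaller box, the law inside is again of this form. By uniform convexity \cite{BGL}, if $F$ is a $\sigma$-Lipschitz function of $\nabla\phi$ for the $\ell^2$ norm, then
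\begin{equation}\label{conc}
\E(e^{F-\E F})\le e^{\sigma^2/(2c_-)}.
\end{equation}
For $F=\la\varrho,\phi\ra$ one can take $\sigma^2=\la\varrho,G\varrho\ra$, with $G$ the Green function of $Q$. For $h$ supported in $Q$, integration by parts gives
\begin{equation}\label{ibp}
\E\big(F\,\la\nabla h,V'(\nabla\phi)\ra\big)=\E\big(F\,\la\rho,h\ra+\partial_hF\big).
\end{equation}

The law $\bP_Q^{b,\rho}$ is reversible and ergodic for the Langevin dynamics
\[d\phi_t=\big(-\nabla^*V'(\nabla\phi_t)+\rho\big)dt+\sqrt2\,d\mathsf B_t.\]
The difference $w$ of two solutions driven by the same noise satisfies
\begin{equation}\label{heat}
\partial_tw=-\nabla^*(a\nabla w)+\varrho,\qquad c_-\le a(t,e)\le c_+,
\end{equation}
where $\varrho$ is the difference of the charges. We need three standard estimates for (\ref{heat}), valid for arbitrary measurable $a$. The first two are the De Giorgi--Nash estimates, see \cite[Appendix B]{GOS} and \cite{DD}. The third follows by multiplying (\ref{heat}) by $\chi^2w$ for a cutoff $\chi$.
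\begin{itemize}
\item[(P1)] There is $\alpha\in(0,1)$ such that, if $\varrho=0$ and (\ref{heat}) holds on $[t-R^2,t]\times Q_R(z)$, then $|w_t(y)-w_t(y')|\le C(|y-y'|/R)^\alpha\sup|w|$ for $y,y'\in Q_{R/2}(z)$.
\item[(P2)] If $\varrho=0$ and the boundary values are zero, then $\|w_t\|_\infty\le C\|w_0\|_1/(1+t)$.
\item[(P3)] If (\ref{heat}) holds on $[0,L^2]\times Q_{4L}$, then
\[L^{-2}\int_0^{L^2}\|\nabla w_t\|^2_{\ell^2(Q_{3L})}dt\le C\big(\sup|w|+\sup_t\|\varrho_t\|_1\big)^2.\]
\end{itemize}

\begin{lemma}\label{coupling}
(i) The laws $\bP_{Q_R}^{b,\rho}$ and $\bP_{Q_R}^{b',\rho}$ can be coupled so that almost surely $\|\phi-\phi'\|_\infty\le\|b-b'\|_\infty$ and, for $r\le R/2$,
\[\osc_{Q_r}(\phi-\phi')\le C(r/R)^\alpha\osc(b-b').\]
(ii) Under $\bP_{Q_N}^{0,\rho}$, for all $y,y'$,
\begin{gather*}
|\E\phi(y)-\E\phi(y')|\le C\|\rho\|_1\log(2+|y-y'|),\\
\|\E\nabla\phi\|_2^2+\|\E V'(\nabla\phi)\|_2^2\le C\|\rho\|_1^2\log N.
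\end{gather*}
\end{lemma}
\begin{proof}
(i) Run both dynamics with the same noise, from initial conditions that differ by the constant $\min(b-b')$. By the maximum principle, the difference stays between $\min(b-b')$ and $\max(b-b')$. Apply (P1), and take a limit point of the joint law as $t\to\infty$.

(ii) Run the dynamics with charges $\rho$ and $0$, with the same noise and initial condition. The difference is $w_t=\int_0^tP_{s,t}\rho\,ds$, where $P_{s,t}$ is the propagator of (\ref{heat}). Odd reflection across the sides of the box extends $P_{s,t}\rho$ to a solution on $\Z^2$. Hence (P1) and (P2) give
\[|P_{s,t}\rho(y)-P_{s,t}\rho(y')|\le\frac{C\|\rho\|_1}{1+t-s}\min\Big\{1,\Big(\frac{|y-y'|}{\sqrt{t-s}}\Big)^\alpha\Big\},\]
so that $|w_t(y)-w_t(y')|\le C\|\rho\|_1\log(2+|y-y'|)$. Multiplying (\ref{heat}) by $w$, we then get
\[c_-\int_0^t\|\nabla w_s\|_2^2\,ds\le\int_0^t\la\rho,w_s\ra\,ds\le Ct\|\rho\|_1^2\log N.\]
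As $V$ is even, $\phi$ and $V'(\nabla\phi)$ are centered when the charge is $0$. Therefore $\E w_t\to\E\phi$ and $\E(a\nabla w_t)\to\E V'(\nabla\phi)$, and both claims follow.
\end{proof}

By (ii), (\ref{conc}) and a union bound, if $\|\rho\|_1\le3\Theta$ and $L\ge2$, then
\begin{equation}\label{osc}
\bP_{Q_N}^{0,\rho}\big(\osc_{Q_L(z)}\phi\ge C\log L+t\big)\le e^{-ct^2/\log L},\qquad t\ge0.
\end{equation}

\subsection{A change of measure and the auxiliary field}
\begin{proof}[Proof of Proposition \ref{onepoint}(i)]
Suppose that $x\in Q_N$ and $x'\in Q_{N'}$ are both at distance at least $R$ from the boundary of their box. Condition on the fields outside $Q_R(x)$ and $Q_R(x')$, and use Lemma \ref{coupling}(i) and (\ref{osc}). The laws of $\eta|_{Q_r}$ under $\bP^\theta_{N,x}$ and $\bP^\theta_{N',x'}$ are then at Wasserstein distance at most $C(r/R)^\alpha\log R$, for the supremum norm. Hence these laws converge, uniformly in $\theta\le\Theta$. Each of them is continuous in $\theta$, and so is the limit.
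\end{proof}

The Markov property passes to the limit. In particular, the finite-dimensional marginals of $(\eta(y))_{y\ne0}$ under $\mathbf P^\theta$ have positive densities.

We call \emph{wall} a bounded function $\beta:\Z^2\to[0,\infty)$ with $\beta(0)=0$. Define $\pi_x^\beta$ and $\pi_x$ by
\[\pi_x^\beta(t)\,dt=\bP^\theta_{N,x}(\eta\le-\beta,\ \phi(x)\in dt),\qquad\pi_x(t)\,dt=\bP^\theta_{N,x}(\phi(x)\in dt).\]

\begin{lemma}\label{tip}
The functions $\pi_x^\beta$ and $\pi_x$ are log-concave. For $u>0$,
\[\bP_N(x_N^*=x,\ M_N\ge u,\ \eta_N^*\le-\beta)=\E_N(e^{\theta\phi(x)})\int_u^\infty e^{-\theta t}\pi_x^\beta(t)\,dt,\]
and the same formula with $\pi_x$ gives $\bP_N(\phi(x)\ge u)$.
\end{lemma}
\begin{proof}
The event on the left is almost surely $\{\phi(x)\ge u,\ \eta\le-\beta\}$, which gives the formula. The density of $\bP^\theta_{N,x}$ is log-concave and the set $\{\eta\le-\beta\}$ is convex. Marginals of log-concave functions are log-concave \cite{Prekopa}.
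\end{proof}

\subsection{A homogenization estimate}
For a function $f$ on edges, define
\[[f]_L:=\sup_{z\in\Z^2\setminus\{0\}}(L/|z|)^{1/2}\,\|f(\cdot+z)-f\|_2.\]
If $f$ is supported in $Q_L$, then $\|f\|_2\le[f]_L$, as one sees by taking $z=2Le_1$.

\begin{proposition}\label{flux}
There are $\bar a\in[c_-,c_+]$, $\delta\in(0,1)$ and $C$, depending only on $V$, with the following property. Let $L\ge2$ be an integer and let $f$ be supported in $Q_L$. Let $\Phi:\R^{Q_{4L}}\to[-1,1]$ have a Lipschitz gradient. If $K\ge1$ bounds $\osc b$, $\|\rho\|_1$ and $\sup_\phi\sum_y|\partial_y\Phi(\phi)|$, then
\[\Big|\E_{Q_{4L}}^{b,\rho}\Big(\Phi(\phi)\,\la f,V'(\nabla\phi)-\bar a\nabla\phi\ra\Big)\Big|\le CK^2L^{-\delta}[f]_L.\]
\end{proposition}
\begin{proof}
Adding a constant to the field, we may assume $|b|\le K$. Let $\nu$ be the probability measure proportional to $(2+\Phi)\bP_{Q_{4L}}^{b,\rho}$. Since $\Phi=(2+\Phi)-2$, and since $\Phi=0$ is allowed, it suffices to bound $\la f,\E_\nu(V'(\nabla\phi)-\bar a\nabla\phi)\ra$.

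\emph{Step 1: three dynamics.} Let $T:=2L^2$ and $p:=L^{\alpha/2-1}$. Let $\mathbf h$ be the indicator of the horizontal edges. Take for $(\phi_t)_{t\le T}$ the stationary Langevin dynamics of $\nu$. Its charge is $\rho_t:=\rho+\partial\log(2+\Phi)(\phi_t)$, so $\|\rho_t\|_1\le2K$.

Embed $Q_{4L}$ in the torus of side $10L$. Let $\psi$ solve the uncharged dynamics on this torus, with the same noise as $\phi$ in $Q_{4L}$, started from the Gibbs measure on functions of mean zero. Let $\psi^\circ$ be $\psi$ minus its spatial mean. It is stationary and reversible. Hence $(\psi^\circ_{T-t})_{t\le T}$ solves the same equation as $\psi^\circ$, driven by a Brownian motion $\hat{\mathsf B}$ with values in functions of mean zero. Let $\psi'$ be the stationary dynamics of the energy $\sum_eV(p\mathbf h+\nabla\psi')$ on such functions, driven by $\hat{\mathsf B}$ and started independently. Put
\begin{gather*}
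w_t:=\phi_t-\psi_t,\qquad v_t:=\psi'_{T-t}-\psi_t^\circ,\qquad\xi:=p\mathbf h+\nabla v,\\
J:=V'(\nabla\psi+\nabla w)-V'(\nabla\psi),\qquad J':=V'(\nabla\psi+\xi)-V'(\nabla\psi).
\end{gather*}
The noises cancel, so that
\begin{equation}\label{two}
\partial_tw=-\nabla^*J+\rho_t\quad\text{in }Q_{4L},\qquad\partial_tv=\nabla^*J'\quad\text{on the torus}.
\end{equation}
By translation and reflection symmetry, $\E J'=\bar a_L\,p\mathbf h$ for a number $\bar a_L$ depending only on $V$ and $L$. Let $J'':=J'-\E J'$. Note that $\nabla^*J''=\nabla^*J'$, and that $\E J=\E_\nu V'(\nabla\phi)$ and $\E\nabla w=\E_\nu\nabla\phi$.

\emph{Step 2: a priori bounds.} With suprema over space and $[0,T]$, we claim that
\begin{equation}\label{sup}
\big\|\sup|w|\big\|_{L^4}\le CK\log L,\qquad\big\|\sup|v|\big\|_{L^4}\le C\log L.
\end{equation}
Under $\bP_{Q_{4L}}^{b,\rho}$, Lemma \ref{coupling} gives $|\E\phi(y)|\le CK\log L$. By (\ref{conc}), $\phi(y)$ is sub-Gaussian with variance proxy $C\log L$. The drift at $y$ is centered by (\ref{ibp}), and is sub-Gaussian with proxy $C$. The density of $\nu$ is at most $3$ and the additional drift is at most $K$. The dynamics therefore controls the oscillation of $\phi_t(y)$ on unit time intervals, and a union bound over $O(L^4)$ pairs of a site and an interval bounds $\sup|\phi|$. The same argument applies to $\psi^\circ$ and $\psi'$, which are centered and satisfy (\ref{conc}). Finally, the spatial mean of $\psi$ is a Brownian motion of variance $O(1)$ at time $T$. This proves (\ref{sup}).

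Write $\mathcal K:=K+\sup|w|$ and $\mathcal M:=pL+\sup|v|$. A bar denotes the average over $t\in[0,L^2]$. The function $v_t(y)+py_1$ solves (\ref{heat}) on $\Z^2$ in reversed time, with $\varrho=0$, and its gradient is $\xi$. By (P1) and (P3),
\begin{equation}\label{apriori}
\sup_{t\le L^2}\|\xi_t\|_\infty\le CL^{-\alpha}\mathcal M,\qquad\overline{\|\xi\|^2_{\ell^2(Q_{3L})}}\le C\mathcal M^2,\qquad\overline{\|\nabla w\|^2_{\ell^2(Q_{3L})}}\le C\mathcal K^2.
\end{equation}
On the torus, let $\|F\|_\pm^2:=\la F,(L^{-2}-\Delta)^{\pm1}F\ra$, componentwise. By (\ref{conc}), $\E\la F,J''_t\ra^2\le C\|F\|_2^2$ for deterministic $F$. Expanding in an eigenbasis of $\Delta$, we obtain
\begin{equation}\label{weak}
\E\|J_t''\|_-^2\le C\,\mathrm{tr}\,(L^{-2}-\Delta)^{-1}\le CL^2\log L.
\end{equation}

\emph{Step 3: smooth test functions.} Let $\zeta$ be supported in $Q_{2L}$, with $|\nabla^i\zeta|\le L^{-i}$ for $i=0,1,2$. By definition,
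\[p\mathbf h\,(J-\bar a_L\nabla w)=(J\xi-J'\nabla w)-J\nabla v+J''\nabla w.\]
Multiply by $\zeta$ and sum by parts, using $\nabla(\zeta v)=\zeta\nabla v+v^+\nabla\zeta$ and (\ref{two}). This gives
\begin{multline*}
p\la\zeta\mathbf h,J-\bar a_L\nabla w\ra=\la\zeta,J\xi-J'\nabla w\ra+\frac d{dt}\la\zeta v,w\ra-\la\rho_t,\zeta v\ra\\
+\la J,v^+\nabla\zeta\ra-\la J'',w^+\nabla\zeta\ra.
\end{multline*}
We average over $t\in[0,L^2]$ and take expectations. Since $V''$ is Lipschitz, the terms $V''(\nabla\psi)\xi\nabla w$ cancel in $J\xi-J'\nabla w$, and
\[|J\xi-J'\nabla w|\le C(|\nabla w|+|\xi|)\,|\nabla w|\,|\xi|.\]
By (\ref{apriori}), the time average of the first term is thus at most $CL^{-\alpha}\mathcal M^2\mathcal K^2$ in absolute value. Those of the next three are at most $C\mathcal K\sup|v|$. For the last one we use (\ref{weak}) and $\overline{\|w^+\nabla\zeta\|_+^2}\le CL^{-2}\mathcal K^2$. By (\ref{sup}) and the choice of $p$, each of the five contributions is $O(K^2\log^2L)$. Setting $\mathcal R_L:=\E_\nu(V'(\nabla\phi)-\bar a_L\nabla\phi)$, we have shown that
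\begin{equation}\label{smooth}
|\la\zeta\mathbf h,\mathcal R_L\ra|\le CK^2L^{1-\alpha/2}\log^2L.
\end{equation}
By symmetry the same holds for vertical edges, with the same $\bar a_L$.

\emph{Step 4: convergence of $\bar a_L$.} Fix a non-zero smooth $h_0$ supported in $\frac12\mathsf Q$. Let $h:=h_0(\cdot/L)$ and $\rho:=-\Delta h$, and work under $\bP_{Q_{8L}}^{0,\rho}$. By (\ref{ibp}), $\E\la\nabla h,V'(\nabla\phi)\ra=\|\nabla h\|_2^2\asymp1$. For $L'\in[L,2L]$, apply (\ref{smooth}) conditionally on the field outside $Q_{4L'}$ and use (\ref{osc}). We get
\[\|\nabla h\|_2^2=\bar a_{L'}\,\E\la\rho,\phi\ra+O(L^{-\alpha/3}).\]
Now $\E\la\rho,\phi\ra$ is the integral over $s\in[0,1]$ of the variance of $\la\rho,\phi\ra$ under the charge $s\rho$. This variance lies between $\|\nabla h\|_2^2/c_+$, by the Cram\'er--Rao inequality, and $\|\nabla h\|_2^2/c_-$, by (\ref{conc}). Hence $\bar a_{L'}-\bar a_L=O(L^{-\alpha/3})$, and $\bar a_L=\bar a+O(L^{-\alpha/3})$ for some $\bar a\in[c_-,c_+]$.

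\emph{Step 5: general test functions.} By (\ref{sup}) and (\ref{apriori}), the norms of $\E_\nu\nabla\phi$ and $\mathcal R_L$ in $\ell^2(Q_{3L})$ are at most $CK\log L$. Assume $[f]_L=1$, and let $f_s$ be the convolution of $f$ with a smooth probability kernel of range $s:=L^{1-\alpha/8}$. Then $\|f-f_s\|_2\le CL^{-\alpha/16}$ and $|\nabla^if_s|\le Cs^{-1-i}$ for $i\le2$. Each component of $f_s$ is therefore $CL^2s^{-3}$ times a function $\zeta$ as in Step 3. It follows that
\[|\la f,\mathcal R_L\ra|\le CKL^{-\alpha/16}\log L+CK^2L^{-\alpha/8}\log^2L.\]
Replacing $\bar a_L$ by $\bar a$ costs $CKL^{-\alpha/3}\log L$. The proposition follows with $\delta=\alpha/20$.
\end{proof}

\subsection{Application to exponential moments}
From now on, $g:=1/(2\pi\bar a)$ and $\G:=G/\bar a$.

\begin{lemma}\label{coulomb}
If $\|\rho\|_1\le3\Theta$, then for all $x\in Q_N$,
\[\big|\E_{Q_N}^{0,\rho}\phi(x)-\G\rho(x)\big|\le C,\qquad\Big|\log\E_N(e^{\la\rho,\phi\ra})-\tfrac12\la\rho,\G\rho\ra\Big|\le C.\]
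\end{lemma}
\begin{proof}
Let $\mathcal R:=\E_{Q_N}^{0,\rho}(V'(\nabla\phi)-\bar a\nabla\phi)$ and $G_x:=G(x,\cdot)$. By (\ref{ibp}) with $h=G_x$,
\begin{equation}\label{mean}
\E_{Q_N}^{0,\rho}\phi(x)=\G\rho(x)-\bar a^{-1}\la\nabla G_x,\mathcal R\ra.
\end{equation}
Let $\mathsf d(z):=\min(d_z,|z-x|_\infty)$. Take a Whitney partition of unity $(\chi_i)$, with $0\le\sum\chi_i\le1$ and $\sum\chi_i=1$ on $\{\mathsf d\ge C\}$. Here $\chi_i$ is supported in $Q_{L_i}(z_i)$, these boxes have bounded overlap, $L_i\ge2$ is a power of $2$, $8L_i\le\mathsf d(z_i)\le CL_i$, and $|\nabla\chi_i|\le C/L_i$.

By Lemma \ref{coupling}(ii) and (\ref{conc}), $|\mathcal R|\le C$. With (\ref{green}), the edges where $\mathsf d\le C$ contribute $O(1)$ to (\ref{mean}). Next, apply Proposition \ref{flux} conditionally on the field outside $Q_{4L_i}(z_i)$, and use (\ref{osc}):
\[|\la\chi_i\nabla G_x,\mathcal R\ra|\le CL_i^{-\delta/2}o_i,\qquad o_i:=[\chi_i\nabla G_x]_{L_i}.\]
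The function $G_x$ is positive and harmonic in $Q_{8L_i}(z_i)$. By interior derivative estimates, (\ref{green}) and Harnack's inequality,
\[o_i\le C\osc_{Q_{4L_i}(z_i)}G_x\le C\min\Big\{1,\ L_i^{-2}\sum_{z\in Q_{L_i}(z_i)}G_x(z)\Big\}.\]
Among the boxes of a given size $L$, boundedly many are within distance $CL$ of $x$, and the others are within distance $CL$ of the boundary. So $\sum_{i:L_i=L}o_i\le C$ by (\ref{green}). Summing over $L$ gives the first claim. For the second, integrate $\frac d{ds}\log\E_N(e^{s\la\rho,\phi\ra})=\E_{Q_N}^{0,s\rho}\la\rho,\phi\ra$ over $s\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onepoint}(ii)]
Take $\rho=\theta\delta_x$ in (\ref{mean}), with $x/N$ in a compact subset of $\mathsf Q$. Let $\chi$ be a fixed cutoff at scale $R$ around $x$. We estimate $\la(1-\chi)\nabla G_x,\mathcal R\ra$ as above.

Within distance $C\sqrt N$ of the boundary, $\nabla G_x=O(1/N)$ by odd reflection. By the Cauchy--Schwarz inequality and Lemma \ref{coupling}(ii), the boxes in this strip and the edges next to the boundary contribute $O(N^{-1/4}\sqrt{\log N})$. All other boxes meeting the support of $1-\chi$ have $L_i\ge cR$, and they contribute $O(R^{-\delta/2})$.

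By the proof of part (i), $\la\chi\nabla G_x,\mathcal R\ra$ converges as $N\to\infty$, to a limit that depends only on $R$ and $\theta$. Letting $R\to\infty$, we see that $\E^\theta_{N,x}\phi(x)-\theta\G(x,x)$ converges boundedly to a function of $\theta$ alone. Integrating in $\theta$ and inserting the asymptotics of $G(x,x)$ completes the proof.
\end{proof}

\section{Limit estimates for the auxiliary field}\label{aux}
Both theorems follow from the next proposition, whose proof takes up this section.

\begin{proposition}\label{main}
For every wall $\beta$ there is a continuous function $\Xi(\cdot,\beta):[\theta^*,\infty)\to(0,\infty)$ with the following property. Assume (\ref{asu}) and $\theta_N\to\theta$, and define $\pi_x^\beta,\pi_x$ with the parameter $\theta_N$. For each $t\ge0$, uniformly in $x$ with $d_x\ge N/n$,
\[\int_t^\infty e^{-\theta_Ns}\pi_x^\beta(u_N+s)\,ds\sim(\theta_N-\theta^*)\,\Xi(\theta,\beta)\,\frac{e^{-\theta t}}{\theta\sqrt{2\pi gn}}.\]
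The same holds for $\pi_x$, without the factor $(\theta_N-\theta^*)\Xi(\theta,\beta)$.
\end{proposition}

We write $\bP:=\bP^\theta_{N,x}$ with $\theta\in[\theta^*,\Theta]$, and translate the box so that $x$ is the origin. All estimates are uniform in $N$, $x$ and $\theta$. Let $\vep:=\theta-\theta^*$ and $\mu:=g\vep$, and recall that $g(\theta^*)^2=4$.

\subsection{The backward random walk}
For $t\ge0$, define
\[B_t:=\{y:2\pi\mathfrak a(y)<t\},\qquad H_t:=\Big(\frac t{2\pi}-\mathfrak a\Big)_+,\qquad\omega_t:=\delta_0+\Delta H_t.\]
The set $B_t$ is a disc of radius $e^{t-\kappa}$, up to an error $O(1)$ on the radius. Since $\omega_t=\Delta\max(\mathfrak a,\frac t{2\pi})\ge0$ has total mass $1$, it is a probability measure. It is carried by the points within bounded distance of the corresponding circle.

Fix a large constant $k_0$ and let $n_x:=\lfloor\log d_x\rfloor-k_0$. For integers $0\le k\le n_x$, let
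\[\bar\phi_k:=\la\omega_k,\phi\ra,\qquad S_k:=\phi(0)-\bar\phi_k-g\theta^*k=-\la\omega_k,\eta\ra-g\theta^*k.\]
Let $\F_k$ be generated by the values of $\eta$ on $B_k$ and its neighbours, so that $S_k$ is $\F_k$-measurable. We have $G\omega_k=G(0,\cdot)-H_k$, and hence
\begin{equation}\label{Gomega}
\G\omega_k=g(\log d_x-k)+O(1)\quad\text{on }B_{k+2}.
\end{equation}
As $\|\nabla H_k\|_2^2\le H_k(0)=k/(2\pi)$, Lemma \ref{coulomb} and (\ref{conc}) give, for $k\ge1$ and $t\ge0$,
\begin{equation}\label{Sconc}
\bP(|S_k-\mu k|\ge t)\le Ce^{-ct^2/k},\qquad\bP(|\bar\phi_{n_x}|\ge t)\le Ce^{-ct^2}.
\end{equation}

\begin{lemma}\label{walk}
Let $k_0\le k<m\le n_x$. On an enlarged probability space there is a Brownian motion $W$ started from $0$, with drift $\mu$ and variance $g$, independent of $\F_k$, such that
\[\E\max_{k\le j\le m}|S_j-S_k-W_{j-k}|\le Ce^{-ck}.\]
\end{lemma}
\begin{proof}
Fix $j\in[k,m)$ and let $\tau:=e^{-\delta j/4}$. Put
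\[h:=H_{j+1}-H_j,\qquad\tilde h:=H_{j+1}-H_{j+\tau},\qquad X:=\la\nabla h,\nabla\phi\ra,\qquad\tilde X:=\la\nabla\tilde h,\nabla\phi\ra.\]
Then $X=S_{j+1}-S_j+g\theta^*$. Each of $\nabla h$ and $\nabla\tilde h$ is $O(e^{-j})$. Apart from the edges within bounded distance of two circles, it equals $-\nabla\mathfrak a$ in an annulus and $0$ elsewhere. So both satisfy $\|f(\cdot+z)-f\|_2^2\le C|z|e^{-j}$. Moreover,
\[\tilde h(0)=\frac{1-\tau}{2\pi},\qquad\la\nabla\tilde h,\nabla h\ra=\frac1{2\pi}+O(\tau),\qquad\|\nabla(h-\tilde h)\|_2^2=O(\tau).\]
Proposition \ref{flux} in one box of size $Ce^j$, with (\ref{ibp}) and (\ref{osc}), gives $\E(X-\tilde X)=O(\tau)$. By (\ref{conc}), $\E|X-\tilde X|\le C\sqrt\tau$.

Let $\varphi:\R\to\R$ have a Lipschitz derivative, with $|\varphi|,|\varphi'|\le1$. Adding a multiple of $\tilde h$ to $\phi$ does not change the variables generating $\F_j$. So (\ref{ibp}) yields
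\[\E\big(\varphi(X)\la\nabla\tilde h,V'(\nabla\phi)\ra\,\big|\,\F_j\big)=\frac1{2\pi}\E\big(\theta\varphi(X)+\varphi'(X)\,\big|\,\F_j\big)+O(\tau).\]
The support of $\nabla\tilde h$ is at distance at least $c\tau e^j$ from $B_j$. With a partition of unity, write $\nabla\tilde h$ as a sum of $O(\tau^{-2})$ functions $f_i$. Each is supported in a box $Q_L(z_i)$ with $L\asymp\tau e^j$ and satisfies $[f_i]_L\le C$, and $Q_{4L}(z_i)$ avoids $B_j$ and its neighbours. Also $\sum_y|\partial_y\varphi(X)|\le\|\omega_j-\omega_{j+1}\|_1\le2$. We can thus apply Proposition \ref{flux} with $\Phi=\varphi(X)$, conditionally on the field outside $Q_{4L}(z_i)$. Summing over $i$, we obtain
\[\big|\E\big((X-g\theta)\varphi(X)-g\varphi'(X)\,\big|\,\F_j\big)\big|\le C\mathcal Z,\]
where
\[\mathcal Z:=\tau+\E\big(|X-\tilde X|+\tau^{-2}L^{-\delta}(1+\osc_{B_{j+2}}\phi)^2\,\big|\,\F_j\big).\]
The variable $\mathcal Z$ does not depend on $\varphi$, and $\E\mathcal Z\le Ce^{-cj}$ by (\ref{osc}).

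For a $1$-Lipschitz test function, the solution of Stein's equation for $\mathcal N(g\theta,g)$ is bounded by a constant, together with its first two derivatives \cite[Chapter 2]{CGS}. Hence the $L^1$ Wasserstein distance between $\mathcal N(g\theta,g)$ and the law of $X$ given $\F_j$ is at most $C\mathcal Z$. This conditional law has no atoms, because $\la\nabla\tilde h,\nabla h\ra\ne0$. The conditional quantile transform of $X$ is therefore an $\F_{j+1}$-measurable variable $Z_j$ with law $\mathcal N(g\theta,g)$, independent of $\F_j$, such that $\E|X-Z_j|\le Ce^{-cj}$.

The variables $Z_k,\dots,Z_{m-1}$ are thus i.i.d.\ and independent of $\F_k$. To obtain $W$, interpolate the partial sums of $Z_j-g\theta^*$ by independent Brownian bridges.
\end{proof}

\subsection{The maxima in the annuli}
The annuli $B_{j+1}\setminus B_j$ play the role of the subtrees along the spine. For $0\le j<n_x$, let
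\[\Lambda_j:=\max_{B_{j+1}\setminus B_j}\phi-\bar\phi_j-g\theta^*j,\qquad\text{so that}\qquad\max_{B_{j+1}\setminus B_j}\eta=\Lambda_j-S_j.\]
Define also
\[Y_j:=\sum_{y\in B_{j+1}\setminus B_j}e^{\theta^*(\phi(y)-\bar\phi_j-g\theta^*j)},\qquad Y_{\rm out}:=\sum_{y\notin B_{n_x}}e^{\theta^*(\phi(y)-g\theta^*n)},\]
where the last sum runs over the sites of the box. For $y\in B_{j+1}\setminus B_j$ and $\varrho:=\delta_y-\omega_j$, the estimates (\ref{green}) and (\ref{Gomega}) give $\G\varrho(0)=O(1)$ and $\la\varrho,\G\varrho\ra=gj+O(1)$. By Lemma \ref{coulomb}, each of the $O(e^{2j})$ terms of $Y_j$ has mean at most $Ce^{2j-4j}$. For $y\notin B_{n_x}$ we have $\G(0,y)=O(1)$, so that $\E e^{\theta^*\phi(y)}\le CN^2$. Thus
\begin{equation}\label{Y}
\E Y_j\le C,\qquad\E Y_{\rm out}\le C.
\end{equation}

\begin{lemma}\label{annuli}
There is $A_0$ such that $\bP(|\Lambda_j|\ge A_0\log j)\le Cj^{-30}$ for $2\le j<n_x$.
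\end{lemma}
\begin{proof}
The upper tail follows from $e^{\theta^*\Lambda_j}\le Y_j$ and (\ref{Y}). For the lower tail, we show that a box produces a high point with polynomially small probability, and then use many boxes.

\emph{Step 1.} Let $R$ be large, $q:=\log R$ and $1\le r\le R/2$. We claim that
\begin{equation}\label{lower1}
\bP_R\Big(\max_{Q_r}\phi\ge g\theta^*q-C\log q\Big)\ge(r/R)^2q^{-C}.
\end{equation}
Let $Y:=\sum_{y\in Q_R}e^{\theta^*(\phi(y)-g\theta^*q)}$ and $\mathcal H_z:=\{\phi(z)\ge g\theta^*q-C\log q\}$. By Lemma \ref{coulomb}, the left-hand side of (\ref{lower1}) is at least
\[\sum_{z\in Q_r}\E_R\big(1_{\mathcal H_z}e^{\theta^*(\phi(z)-g\theta^*q)}/Y\big)\ge cR^{-2}\sum_{z\in Q_r}\E^{\theta^*}_{R,z}(1_{\mathcal H_z}/Y).\]
We now use the notation of this section under $\bP^{\theta^*}_{R,z}$. Then $\mu=0$ and $m:=n_z=q+O(1)$. We have
\[\phi(z)-g\theta^*q=S_m+\bar\phi_m+O(1),\qquad Y=e^{\theta^*(\phi(z)-g\theta^*q)}\sum_{j<m}e^{-\theta^*S_j}Y_j+Y_{\rm out}.\]
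Let $k:=\lceil A\log q\rceil$ with $A$ large. By (\ref{Sconc}), $\max_{j\le k}|S_j|\le k$ with probability at least $1/2$. Independently, the Brownian motion of Lemma \ref{walk} stays above $-1$ until time $m-k$ and ends in $[0,1]$ with probability at least $cq^{-3/2}$. Outside an event of probability $O(q^{-3})$, the error in Lemma \ref{walk} is at most $1$, $|\bar\phi_m|\le k$, and $\sum_jY_j+Y_{\rm out}\le q^4$. So with probability at least $cq^{-3/2}$, the event $\mathcal H_z$ holds and $Y\le q^C$. This proves (\ref{lower1}).

\emph{Step 2.} Take $r:=\lfloor Rq^{-3/\alpha}\rfloor$, and let $(\phi)_{Q_r}$ be the average of $\phi$ over $Q_r$. Under $\bP_R$ it is centered and sub-Gaussian with proxy $C\log q$. Together with (\ref{lower1}), this gives a constant $C_1$ such that the event
\begin{equation}\label{lower2}
\max_{Q_r}\phi-(\phi)_{Q_r}\ge g\theta^*q-C_1\log q
\end{equation}
has probability at least $q^{-C_1}$. By Lemma \ref{coupling}(i), after increasing $C_1$, the same is true under $\bP_{Q_R}^{b,0}$ whenever $\osc b\le q^2$.

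\emph{Step 3.} Return to $\bP$. Let $j$ be large and $R:=\lfloor e^jj^{-(C_1+1)/2}\rfloor$. The annulus $B_{j+1}\setminus B_j$ contains of order $j^{C_1+1}$ boxes $Q_R(z_i)$ at mutual distance at least $2$. Given the field outside them, they are independent and carry no charge. By (\ref{osc}), all their boundary values have oscillation at most $q^2$, except with probability $Ce^{-cj}$. So, except with probability $Ce^{-cj}$, one of the boxes satisfies (\ref{lower2}).

By Lemma \ref{coulomb}, (\ref{Gomega}) and (\ref{conc}), each $(\phi)_{Q_r(z_i)}-\bar\phi_j$ has mean $O(1)$ and is sub-Gaussian with proxy $C\log j$. For $A$ large, all these variables exceed $-A\log j$, except with probability $Cj^{-30}$. As $q=j-O(\log j)$, the lemma follows.
\end{proof}

Fix a wall $\beta$, and let
\[E_{k,m}:=\{\eta\le-\beta\text{ on }B_m\setminus B_k\},\qquad E_m:=\{\eta\le-\beta\text{ on }B_m\}\in\F_m.\]

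\begin{lemma}\label{sandwich}
There is $A$ with the following property. Let $k_0\le k<m\le\min(k^2,n_x)$ and $\ell:=A\log m$. Let $W$ be as in Lemma \ref{walk} and $\underline W:=\min_{[0,m-k]}W$. Outside an event of probability $O(m^{-10})$, we have $|S_m-S_k-W_{m-k}|\le1$ and
\[\{S_k-\ell+\underline W>0\}\subset E_{k,m}\subset\{S_k+\ell+\underline W>0\}.\]
\end{lemma}
\begin{proof}
The event $E_{k,m}$ implies $S_j\ge\Lambda_j$ for all $j\in[k,m)$. It is implied by $S_j\ge\Lambda_j+\|\beta\|_\infty$ for all these $j$. Outside an event of probability $O(m^{-10})$, all these $|\Lambda_j|$ are at most $A_0\log m$, the error in Lemma \ref{walk} is at most $1$, and $W$ oscillates by at most $C\log m$ on each unit interval.
\end{proof}

\subsection{The constant and the decoration}
Let $\s(z):=(1-e^{-2\vep z_+})/\vep$, with $\s(z):=2z_+$ when $\vep=0$. This function is non-decreasing, $2$-Lipschitz, and continuous in $(\theta,z)$. By optional stopping and the reflection principle,
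\begin{equation}\label{BM}
\E\big(\s(z+W_t);\,z+\min_{[0,t]}W>0\big)=\s(z),\qquad\bP\big(z+\min_{[0,t]}W>0\big)\le Cz_+(t^{-1/2}+\vep).
\end{equation}

\begin{lemma}\label{cauchy}
Let $k$ be large and $k<m\le n_x$. For every $\F_k$-measurable $F$ with values in $[0,1]$,
\begin{equation}\label{cauchy1}
\big|\E(F\,\s(S_m);E_m)-\E(F\,\s(S_k);E_k)\big|\le Ck^{-1/13}.
\end{equation}
If moreover $m\le k^2$, then with $\ell=A\log m$,
\begin{equation}\label{cauchy2}
\E\big(\s(S_k+\ell)-\s(S_k-\ell);E_k\big)\le Ck^{-1/13}.
\end{equation}
\end{lemma}
\begin{proof}
We start with (\ref{cauchy2}). Suppose first that $\vep\ge k^{-1/3}$. By (\ref{Sconc}), $S_k-\ell\ge\mu k/2$ except with probability $Ce^{-ck^{1/3}}$. On $[\mu k/2,\infty)$ we have $\s'\le2e^{-gk^{1/3}}$, and (\ref{cauchy2}) follows.

If $\vep<k^{-1/3}$, we bound the left-hand side by $4\ell\,\bP(E_k)$. Let $k':=\lceil\sqrt k\rceil$, so that $\E|S_{k'}|\le Ck^{1/4}$ by (\ref{Sconc}). Lemma \ref{sandwich} for the pair $(k',k)$ and (\ref{BM}) give $\bP(E_k)\le Ck^{1/4-1/3}$. This proves (\ref{cauchy2}).

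Still assuming $m\le k^2$, we use $E_m=E_k\cap E_{k,m}$, Lemma \ref{sandwich} and (\ref{BM}) to get
\[\E(F\,\s(S_k-\ell);E_k)-Cm^{-4}\le\E(F\,\s(S_m);E_m)\le\E(F\,\s(S_k+\ell);E_k)+Cm^{-4}.\]
Here the exceptional event was handled by the Cauchy--Schwarz inequality. With (\ref{cauchy2}), this proves (\ref{cauchy1}) for $m\le k^2$. The general case follows by summing along $k,k^2,k^4,\dots$
\end{proof}

For fixed $k$, the variable $S_k$ is uniformly integrable and the boundary of $E_k$ is $\mathbf P^\theta$-negligible. By Proposition \ref{onepoint}(i), $\E(\s(S_k);E_k)$ converges as $d_x\to\infty$ to
\[\Xi_k(\theta,\beta):=\mathbf E^\theta(\s(S_k);E_k).\]
The convergence is uniform in $\theta$, and $\Xi_k$ is continuous in $\theta$. By (\ref{cauchy1}), the limit $\Xi(\theta,\beta):=\lim_k\Xi_k(\theta,\beta)$ exists, with
\begin{equation}\label{rate}
|\Xi(\theta,\beta)-\Xi_k(\theta,\beta)|\le Ck^{-1/13}.
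\end{equation}
It is therefore continuous on $[\theta^*,\infty)$. Using (\ref{cauchy1}) once more, we get, uniformly in $\theta$,
\begin{equation}\label{Xilimit}
\E(\s(S_k);E_k)-\Xi(\theta,\beta)\to0\quad\text{as }k\to\infty\text{ with }k\le n_x.
\end{equation}
If $\theta>\theta^*$, then $\vep\,\s(S_k)\to1$ in probability by (\ref{Sconc}), so that
\begin{equation}\label{XiC}
(\theta-\theta^*)\,\Xi(\theta,\beta)=\mathbf P^\theta(\eta\le-\beta).
\end{equation}

\begin{lemma}\label{positive}
We have $\Xi(\theta,\beta)>0$ for all $\theta\ge\theta^*$.
\end{lemma}
\begin{proof}
Take as coordinates the values of $\eta$ at the non-zero sites of the box, and its common value $-\phi(0)$ outside. In these coordinates the energy of $\bP$ has non-positive mixed second derivatives, so the FKG inequality holds \cite{Preston}. The indicators of $E_k$ and $E_{k,m}$, and the variable $\s(S_m)$, are non-increasing functions of $\eta$. Recall also that $\mathbf P^\theta(E_k)>0$ for every $k$. The inequalities below are proved under $\bP$ and pass to the limit $\mathbf P^\theta$.

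If $\theta>\theta^*$, then (\ref{Sconc}) and Lemma \ref{annuli} give $\bP(E_{k,m})\ge1/2$ for a large fixed $k$ and all $m$. Hence $\mathbf P^\theta(\eta\le-\beta)\ge\mathbf P^\theta(E_k)/2>0$, and we conclude by (\ref{XiC}).

Let $\theta=\theta^*$. Lemma \ref{walk} shows that $\bP(S_k\ge\sqrt k)\ge c$ for large $k$. By Lemma \ref{sandwich}, the reflection principle and (\ref{BM}), there are $c_1>0$ and $k_1$ such that for $k\ge k_1$,
\[\bP(E_{k,k^2})\ge c_1k^{-1/2},\qquad\E(\s(S_{k^2});E_{k,k^2})\ge\E\,\s(S_k-\ell)-Ck^{-8}\ge c_1k^{1/2}.\]
Let $k_{i+1}:=k_i^2$, so that $k_1\cdots k_{i-1}\le k_i$. By the FKG inequality,
\[\Xi_{k_{i+1}}(\theta^*,\beta)\ge\mathbf P^{\theta^*}(E_{k_1})\Big(\prod_{j=1}^{i-1}c_1k_j^{-1/2}\Big)c_1k_i^{1/2}\ge\mathbf P^{\theta^*}(E_{k_1})\,c_1^i.\]
Since $k_i$ grows doubly exponentially, this exceeds the error in (\ref{rate}) for large $i$.
\end{proof}

We can now define the decoration. Take $\beta=0$. The bound (\ref{cauchy1}) passes to $\mathbf P^\theta$ for continuous $F$. It shows that the measures $\s(S_m)1_{E_m}\mathbf P^\theta$ converge in total variation on each $\F_k$ as $m\to\infty$. The limits are consistent and have mass $\Xi(\theta,0)$. After normalization they define, by Kolmogorov's theorem, the law of a field $D(\theta)\le0$. For every wall $\beta$,
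\begin{equation}\label{lawD}
\mathrm P(D(\theta)\le-\beta)=\Xi(\theta,\beta)/\Xi(\theta,0).
\end{equation}
For finitely supported $\beta$, this is the definition. In general, apply it to $\beta1_{B_k}$ and let $k\to\infty$, using (\ref{rate}) and the fact that $\Xi_k$ depends only on $\beta|_{B_k}$. By (\ref{XiC}), $D(\theta)$ has law $\mathbf P^\theta(\,\cdot\mid\eta\le0)$ when $\theta>\theta^*$.

\begin{proof}[Proof of Proposition \ref{main}]
Take any sequence of sites $x$ with $d_x\ge N/n$, and use the parameter $\theta_N$ in $\bP$, $\vep$, $\mu$ and $\s$. Then $u_N=g\theta^*n+\mu n$. By (\ref{asu}) we can choose $\sigma=\sigma_N$ such that
\[\log n\ll\sigma\ll\min(\mu n,\sqrt n).\]
Let $m:=n_x=n-O(\log n)$, $k:=\lceil\sqrt m\rceil$ and $T:=m-k$.

\emph{Step 1: windows of size $\sigma$.} Let $I$ be a compact interval of positive length. By (\ref{Sconc}) and (\ref{Y}), outside an event of probability $O(n^{-10})$,
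\[|\phi(0)-g\theta^*n-S_m|\le C\log n,\qquad\phi\le g\theta^*n+C\log n\ \text{ outside }B_m.\]
If in addition $\phi(0)\in u_N+\sigma I$, the constraint $\eta\le-\beta$ holds automatically outside $B_m$, because $\mu n\gg\sigma\gg\log n$. By Lemma \ref{sandwich}, up to an error $O(n^{-10})$, the probability $\bP(\eta\le-\beta,\ \phi(0)\in u_N+\sigma I)$ therefore lies between the two numbers $\E(\Pi^\pm(S_k\pm\ell);E_k)$, where
\[\Pi^\pm(z):=\bP\big(z+\underline W>0,\ z+W_T\in\mu n+\sigma I^\pm\big).\]
Here $I^\pm$ is $I$ enlarged or shrunk by $C\sigma^{-1}\log n=o(1)$. By the formula for the minimum of a Brownian bridge,
\[\Pi^\pm(z)=\int_{\mu n+\sigma I^\pm}\frac{e^{-(v-z-\mu T)^2/(2gT)}}{\sqrt{2\pi gT}}\Big(1-e^{-2z_+v/(gT)}\Big)dv.\]
In this integral $v/(gT)=(1+o(1))\vep$. By concavity, the last factor is $(1+o(1))\vep\,\s(z)$, uniformly in $z$. The Gaussian exponential is at most $1$, and it is $1-o(1)$ when $|z-\mu k|\le n^{1/3}$. By (\ref{Sconc}), $z=S_k\pm\ell$ satisfies this last bound except with probability $Ce^{-cn^{1/6}}$. Using (\ref{cauchy2}), (\ref{Xilimit}), Lemma \ref{positive} and $\vep\ge1/n$, we conclude that
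\begin{equation}\label{window}
\bP(\eta\le-\beta,\ \phi(0)\in u_N+\sigma I)\sim\sigma|I|\,\gamma_N,\qquad\gamma_N:=\frac{\vep\,\Xi(\theta,\beta)}{\sqrt{2\pi gn}}.
\end{equation}

\emph{Step 2: from windows to the density.} Let $p_N(s):=\pi_x^\beta(u_N+\sigma s)/\gamma_N$. This function is log-concave by Lemma \ref{tip}, and $\int_Ip_N\to|I|$ for every $I$ by (\ref{window}). So every unit interval contains a point where $p_N\ge1-o(1)$, and a point where $p_N\le1+o(1)$.

Interpolating between two points of the first kind gives $\log p_N\ge-o(1)$ on every compact set. For $a>0$, extrapolating from $a+3$ through a point of the second kind in $[a+1,a+2]$ then gives $\log p_N\le o(1)$ on $[-a,a]$. Hence $p_N\to1$ locally uniformly. By concavity again, $p_N(s)\le2e^s$ for all $s\ge0$ when $N$ is large. Since $\sigma\to\infty$, dominated convergence yields
\[\int_t^\infty e^{-\theta_Ns}p_N(s/\sigma)\,ds\to\frac{e^{-\theta t}}\theta,\]
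which is the claim for $\pi_x^\beta$. For $\pi_x$ the proof is the same, with $E_k$ and the constraint on $\underline W$ removed.
\end{proof}

\section{Proof of main results}\label{proofs}
Assume (\ref{asu}) and $\theta_N\to\theta$. Let $\Gamma$ be continuous and positive on $[-1,1]^2$, let $t\ge0$, and let $\beta$ be a wall. By Lemma \ref{tip}, and since $e^{-\theta_Nu_N}=N^{-g\theta_N^2}$,
\begin{multline*}
\E_N\big(\Gamma(x_N^*/N);\ M_N\ge u_N+t,\ \eta_N^*\le-\beta\big)\\
=N^{-g\theta_N^2}\sum_{x\in Q_N}\Gamma(x/N)\,\E_N(e^{\theta_N\phi(x)})\int_t^\infty e^{-\theta_Ns}\pi_x^\beta(u_N+s)\,ds.
\end{multline*}
By Lemma \ref{coulomb}, $\E_N(e^{\theta_N\phi(x)})\le Cd_x^{g\theta_N^2/2}$, and here $g\theta_N^2/2\ge2$. The integral is at most $1$. So the sites with $d_x<N/n$ contribute $O(N^{2-g\theta_N^2/2}n^{-3})$, which is negligible because $\theta_N-\theta^*\ge1/n$. For the other sites we use Proposition \ref{main}, Proposition \ref{onepoint}(ii) and dominated convergence. This gives
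\begin{multline}\label{final}
\E_N\big(\Gamma(x_N^*/N);\ M_N\ge u_N+t,\ \eta_N^*\le-\beta\big)\\
\sim(\theta_N-\theta^*)\,\Xi(\theta,\beta)\,\frac{\Psi(\theta)e^{-\theta t}}{\theta\sqrt{2\pi gn}}\,N^{2-g\theta_N^2/2}\int_{\mathsf Q}\Gamma(z)\rad(z)^{g\theta^2/2}dz.
\end{multline}

\begin{proof}[Proof of Theorem \ref{tail}]
By (\ref{XiC}), $C(\theta)/(\theta-\theta^*)=\Xi(\theta,0)$, which is continuous and positive on $[\theta^*,\infty)$. We have $C(\theta)<1$ because $\eta(e_1)$ has a positive density under $\mathbf P^\theta$.

Passing to a subsequence, we may assume that $\theta_N\to\theta$. Then $(\theta_N-\theta^*)\Xi(\theta,0)\sim C(\theta_N)$, and (\ref{final}) with $\Gamma=1$, $t=0$ and $\beta=0$ is the explicit formula. The same computation with $\pi_x$ in place of $\pi_x^0$ gives $\sum_x\bP_N(\phi(x)\ge u_N)$, and produces the same expression without the factor $C(\theta_N)$.
\end{proof}

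\begin{proof}[Proof of Theorem \ref{cond}]
Divide (\ref{final}) by its value at $\Gamma=1$, $t=0$, $\beta=0$, and use (\ref{lawD}). We get
\begin{multline*}
\E_N\big(\Gamma(x_N^*/N)1_{\{M_N-u_N\ge t,\ \eta_N^*\le-\beta\}}\,\big|\,M_N\ge u_N\big)\\
\to\mathrm E(\Gamma(\mathbf z))\,e^{-\theta t}\,\mathrm P(D(\theta)\le-\beta).
\end{multline*}
Finitely supported walls give the joint convergence of the first three components.

For $a>0$, take $\beta=a1_{B_k^c}$. Then $\Xi_k(\theta,\beta)=\Xi_k(\theta,0)$, so (\ref{rate}) yields
\begin{equation}\label{far}
\lim_{N\to\infty}\bP_N\Big(\sup_{B_k^c}\eta_N^*>-a\,\Big|\,M_N\ge u_N\Big)=\mathrm P\Big(\sup_{B_k^c}D(\theta)>-a\Big)\le C_ak^{-1/13}.
\end{equation}
Thus, outside an event whose probability is small for large $k$, the atoms in $(-a,0]$ of both point measures come from $B_k$. The joint convergence of $\mathcal E_N$ follows.
\end{proof}

\section{Some further properties of the decorations}\label{extra}
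We end with the continuity of the decorations and their behaviour at infinity.

\begin{proposition}
The field $D(\theta)$ and the point measure $\sum_y\delta_{D(\theta)(y)}$ are continuous in distribution on $[\theta^*,\infty)$. For every $\theta\ge\theta^*$, almost surely $D(\theta)(y)\to-\infty$ as $|y|\to\infty$. If $\theta>\theta^*$, then almost surely
\[\limsup_{|y|\to\infty}\frac{D(\theta)(y)}{\log|y|}=-g(\theta-\theta^*).\]
\end{proposition}
\begin{proof}
The continuity of the field follows from (\ref{lawD}) and the continuity of $\Xi(\cdot,\beta)$. The bound (\ref{far}) is uniform in $\theta\in[\theta^*,\Theta]$. It gives the continuity of the point measure, and the convergence to $-\infty$.

The estimates (\ref{Sconc}) on $S_j$ and Lemma \ref{annuli} on $\Lambda_j$ pass to $\mathbf P^\theta$. By the Borel--Cantelli lemma,
\[\frac1j\max_{B_{j+1}\setminus B_j}\eta=\frac{\Lambda_j-S_j}j\to-g(\theta-\theta^*),\qquad\mathbf P^\theta\text{-almost surely}.\]
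For $\theta>\theta^*$, the law of $D(\theta)$ is absolutely continuous with respect to $\mathbf P^\theta$, which gives the last claim.
\end{proof}

\end{document}
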